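# Symplectic rational connectedness is preserved by blow-up but not by blow-down

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hu, Li and Ruan proved that the existence of a nonzero genus zero Gromov–Witten invariant with one point insertion is preserved by symplectic blow-up and blow-down. They speculated that the same holds for two points. We settle the question for any number $k$ of points. Blow-up along an arbitrary symplectic submanifold preserves the property for every $k$. Blow-down fails to preserve it for every $k\ge2$, in every even real dimension at least eight.

## 1. Introduction

Symplectic manifolds and submanifolds are closed and connected. We write $\langle\cdots\rangle^X_A$ for the primary genus zero Gromov–Witten invariants of $X$ in the class $A\in H_2(X;\mathbb Z)$. Call $X$ **$k$-point rationally connected** (**$k$-RC**) if
$$\langle \underbrace{\mathrm{pt},\dots,\mathrm{pt}}_{k},\beta_1,\dots,\beta_m\rangle^X_A\neq0$$
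for some $A\ne0$ and some $\beta_i\in H^*(X)$. In the terminology of [HLR], 1-RC means *uniruled* and 2-RC means *rationally connected*.

### Previous results

The main theorem of Hu–Li–Ruan [HLR] says that 1-RC is invariant under symplectic blow-up and blow-down. Chen–Du–Hu [CDH] extended their approach to weighted blow-ups of orbifolds. Hu, Li and Ruan speculated that 2-RC is also invariant, and noted that their method proves only a disconnected version of this. Hu–Ruan [HR] posed the problem for all $k$.

For $k\ge2$, the results I know of treat special centres or special manifolds. The special centres are points and submanifolds satisfying positivity or convexity conditions [Hu, Ga, La, LY]. The special manifolds include classes of projective threefolds [V, Ti] and toric varieties [Ta].

### New results

**Theorem A.** *Let $p:\tilde X\to X$ be the blow-up of $(X,\omega)$ along any symplectic submanifold. Let $k\ge1$ and $\alpha_1,\dots,\alpha_k\in H^{\rm ev}(X)$. Suppose that*
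$$\langle\alpha_1,\dots,\alpha_k,\beta_1,\dots,\beta_m\rangle^X_A\ne0$$
*with $A\neq 0$ and $\beta_i\in H^*(X)$. Then there are a class $\tilde A\ne0$ with $\omega\cdot p_*\tilde A\le\omega\cdot A$, and classes $\tilde\beta_i\in H^*(\tilde X)$, such that*
$$\langle p^*\alpha_1,\dots,p^*\alpha_k,\tilde\beta_1,\dots,\tilde\beta_{m'}\rangle^{\tilde X}_{\tilde A}\ne0 .$$
*In particular, if $X$ is $k$-RC, then so is $\tilde X$.*

**Theorem B.** *For every $n\ge4$ there are a smooth projective variety $X$ of complex dimension $n$, a Kähler form on $X$, and a symplectic submanifold $Z\subset X$ such that $X$ is not 2-RC, while the symplectic blow-up of $X$ along $Z$ is $k$-RC for every $k$.*

Together with [HLR], these answer the invariance question for every $k$.

**Corollary.** *The property $k$-RC is preserved by symplectic blow-up for every $k\ge1$. It is preserved by symplectic blow-down if and only if $k=1$. In particular, symplectic rational connectedness is not a birational cobordism invariant.*

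Theorem B is deduced from the following criterion.

**Theorem C.** *Let $i:Z\hookrightarrow X$ be a symplectic submanifold of positive dimension and real codimension at least four, with $H^{\rm odd}(X;\mathbb Z)=H^{\rm odd}(Z;\mathbb Z)=0$. Assume:*

1. *Some invariant $\langle\mathrm{pt},i_*1,\beta_1,\dots,\beta_m\rangle^X_A$ with $A\ne0$ is nonzero.*
2. *All invariants $\langle\mathrm{pt},i_*\gamma,\beta_1,\dots,\beta_m\rangle^X_A$ with $A\ne0$ and $\gamma\in H^{>0}(Z)$ vanish.*

*Then $X$ is not 2-RC. For each $k\ge2$, if $Z$ is $k$-RC, then so is the blow-up of $X$ along $Z$.*

I do not know whether blow-down preserves $k$-RC in real dimension six, or when the centre is an algebraic subvariety of a projective variety.

### Method

The main input is Iritani's decomposition of the quantum $D$-module of a blow-up [I1], which Cai [C] extended to symplectic manifolds. Section 2 states exactly what is used. We also use reconstruction by Birkhoff factorization [I1, §5.8], an idea that Iritani credits to Katzarkov–Kontsevich–Pantev–Yu and Hinault–Yu–Zhang–Zhang.

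One would like to recover $X$ from $\tilde X$ by sending the Novikov variable $q$ of the exceptional line to infinity. Curves in $Z$ of negative normal degree make this limit diverge. However, every divergent power of $q$ comes with an exponential in the divisor coordinates of $Z$. This lets us construct a subring in which the limit exists (Section 3). Theorem A comes from the limit, and Theorem C from its first correction.

## 2. The decomposition theorem

### 2.1. Quantum cohomology

We use the symplectic invariants of [HS, Hi], which satisfy the Kontsevich–Manin axioms and the product formula. Put $H(Y)=H^{\rm ev}(Y;\mathbb C)$. Let $\star$ be the big quantum product at $\tau\in H(Y)$, with Novikov variable $Q$. For $\eta\in H^2(Y)$, let $\delta_\eta$ be the derivation $Q^A\mapsto(\eta\cdot A)Q^A$. The quantum connection is
$$\nabla_a=\partial_a+z^{-1}a\star,\qquad \nabla_{\delta_\eta}=\delta_\eta+z^{-1}\eta\star,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}\mathfrak E\star+\mu .$$
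Here $a\in H(Y)$, $\mathfrak E$ is the Euler field, and $\mu=\frac12(\deg-\dim_{\mathbb C}Y)$.

The fundamental solution $M_Y(\tau)$ is a power series in $Q,\tau$ with coefficients in $\operatorname{End}H(Y)[z^{-1}]$. It has the following standard properties; see [I1, §2] and [C, §3.1].
$$z\partial_aM_Y=M_Y\,(a\star),\qquad z\delta_\eta M_Y+\eta M_Y=M_Y\,(\eta\star),\tag{1}$$
$$M_Y=1+z^{-1}\Phi_Y+O(z^{-2}),\qquad \Phi_Y1=\tau,\qquad M_Y|_{Q=0}=e^{\tau/z},\tag{2}$$
$$M_Y(\tau+c+\eta;Q)=e^{(c+\eta)/z}M_Y(\tau;Qe^{\eta})\qquad(c\in H^0,\ \eta\in H^2).\tag{3}$$
A cohomology class written as an operator acts by cup product. Since $\partial_a\Phi_Y=a\star$, for $k\ge1$ we have
$$\big(\partial_{a_1}\cdots\partial_{a_k}\Phi_Y\,b,\ c\big)=\sum_{A,m}\frac{Q^A}{m!}\langle a_1,\dots,a_k,b,c,\underbrace{\tau,\dots,\tau}_m\rangle^Y_A .\tag{4}$$
The $A=0$ part of (4) is constant if $k=1$, and zero if $k\ge2$.

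### 2.2. The blow-up

Let $i:Z\hookrightarrow X$ have real codimension $2r$. If $r=1$, then $\tilde X$ is deformation equivalent to $X$, so we assume $r\ge2$. Let $\iota:E\hookrightarrow\tilde X$ be the exceptional divisor and $\pi:E\to Z$ its projection. Put $\xi=-[E]|_E$, and let $\rho$ be the first Chern class of the normal bundle of $Z$. Then $H(\tilde X)$ is the direct sum of $p^*H(X)$ and the images of the injective maps
$$e_l:H(Z)\to H(\tilde X),\qquad e_l(\gamma)=\iota_*(\xi^l\pi^*\gamma),\qquad 0\le l\le r-2 .$$

Near $Z$, a unitary connection on the normal bundle combines a tame almost complex structure on $Z$ with the complex structure of the fibres. In this way we choose tame almost complex structures on $X$ and $\tilde X$ for which $i$ and $p$ are pseudoholomorphic.

The exponents of $Q$ will range over the monoid generated by the classes of holomorphic spheres in $X$. It contains the images of all sphere classes of $\tilde X$ and $Z$ with holomorphic representatives. Its nonzero elements have positive area, and only finitely many have area below a given bound.

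Introduce a variable $q$ of degree $2(r-1)$ and put
$$w=q^{-1/(r-1)},\qquad \deg w=-2,\qquad \deg z=2 .$$
The Novikov variables of $\tilde X$ and $Z$ are specialized by
$$\tilde Q^{\tilde A}\mapsto Q^{p_*\tilde A}q^{-E\cdot\tilde A},\qquad Q_Z^d\mapsto Q^{i_*d}w^{\rho\cdot d}.$$

Let $\zeta_0,\dots,\zeta_{r-2}$ be the roots of $\zeta^{r-1}=(-1)^r$, and put $\lambda_j=\zeta_j/w$. Put
$$\mathbf H=H(X)\oplus\bigoplus_{j=0}^{r-2}H(Z).$$
Blocks of an endomorphism of $\mathbf H$ carry superscripts $X$ or $j$, with the target first. Define $L:H(\tilde X)[w^{\pm1}]\to\mathbf H[w^{\pm1}]$ by
$$L(p^*\alpha)=(\alpha;\,i^*\alpha,\dots,i^*\alpha),\qquad L(e_l(\gamma))=\big(0;\,((-1)^l\lambda_j^{l+1}\gamma)_j\big).$$
On the vectors $p^*\alpha$ and $w^{l+1}e_l(\gamma)$, the matrix of $L$ is independent of $w$. It is invertible by the Vandermonde determinant.

The symbol $O(w^m)$ denotes a vector or matrix with entries in $w^m\mathbb C[z][[w]]$. A superscript $\circ$ denotes restriction to $Q=\tilde\tau=0$, where $\tilde\tau\in H(\tilde X)$ is the bulk parameter of $\tilde X$.

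**Theorem 2.1 (Iritani; Cai).**

**(a)** *There is a formal change of variables $\tilde\tau\mapsto(\tau,\varsigma_0,\dots,\varsigma_{r-2})\in\mathbf H$ over $\mathbb C((w))[[Q]]$ with invertible Jacobian. There is an isomorphism $\Psi$ from $H(\tilde X)$ to $\mathbf H$ over $\mathbb C[z]((w^{1/2}))[[Q,\tilde\tau]]$. It intertwines the quantum connection of $\tilde X$, in the directions $\tilde\tau,Q,q,z$, with the direct sum of the quantum connections of $X$ and $Z$ pulled back by $\tau$ and the $\varsigma_j$.*

**(b)** *The initial values $\tau^\circ,\varsigma_j^\circ$ are homogeneous of degree two, and*
$$\tau^\circ=h+O(w),\qquad \varsigma_j^\circ=-(r-1)\lambda_j+h_j+O(w)$$
*with $h\in H^2(X)$ and $h_j\in H^2(Z)$. Moreover $\Psi^\circ=\Delta P^\circ L$, where $\Delta=\operatorname{diag}(c_X,c_0w^{r/2},\dots,c_{r-2}w^{r/2})$ for nonzero constants $c_X,c_j$, the matrix $P^\circ$ is homogeneous of degree zero, and*
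$$P^\circ=1+O(w),\qquad (P^\circ)^{Xj}=O(w^2).$$

**Sources.** For projective varieties, both parts are contained in [I1, Theorem 5.18]; see also [I2, §2, (a)–(e)]. There $h=0$ and $c_X=1$, and the asymptotics of $\Psi^\circ$ are written as
$$\begin{aligned}
\Psi_X^\circ(p^*\alpha)&=\alpha+O(q^{-1}),&\Psi_j^\circ(p^*\alpha)&=c_jw^{r/2}\big(i^*\alpha+O(w)\big),\\
\Psi_X^\circ(e_l(\gamma))&=O(q^{-1}),&\Psi_j^\circ(e_l(\gamma))&=c_jw^{r/2}(-1)^l\lambda_j^{l+1}\big(\gamma+O(w)\big).
\end{aligned}$$
Evaluating on $p^*\alpha$ and $w^{l+1}e_l(\gamma)$ gives the form stated in (b).

For symplectic manifolds, (a) is [C, Theorem 3.5], which Cai proves by carrying over Iritani's construction. His statement does not repeat (b). In that construction, the initial values are given by closed formulas in classical cohomology, involving only $i^*$, $i_*$ and the Chern classes of the normal bundle [I1, §5.8.1]. They are therefore the same in the symplectic setting, and we use the theorem with these initial values. The Appendix derives (b) from (a) alone for a class of pairs containing all the examples in Theorem B.

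## 3. A ring in which $q$ can tend to infinity

Put $t=\tau-\tau^\circ$ and $s_j=\varsigma_j-\varsigma_j^\circ$. By the formal inverse function theorem, we may use $(t,s)$ as coordinates in place of $\tilde\tau$. We work in
$$\mathcal A=\mathbb C[z^{\pm1}]((w^{1/2}))[[Q,\tilde\tau]]=\mathbb C[z^{\pm1}]((w^{1/2}))[[Q,t,s]].$$
Split $\mathcal A=\mathcal A_+\oplus\mathcal A_-$ into nonnegative and negative powers of $z$, and write $[\,\cdot\,]_-$ for the projection to $\mathcal A_-$. Both summands are closed under multiplication.

Except when differentiating in $q$, we identify $H(\tilde X)\otimes\mathcal A$ with $\mathbf H\otimes\mathcal A$ through $L$. The unit becomes $\mathbf 1=(1;1,\dots,1)$, and the point class becomes $(\mathrm{pt};0)$. Define
$$N_X=e^{-\tau^\circ/z}M_X(\tau^\circ+t),\qquad N_j=e^{-\varsigma_j^\circ/z}M_Z(\varsigma_j^\circ+s_j),\qquad N=N_X\oplus\bigoplus_jN_j ,$$
where the components of degree 0 and 2 of the initial values are substituted using (3). Also define
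$$P=\Delta^{-1}\Psi L^{-1},\qquad \tilde N=(P^\circ)^{-1}NP .$$
Both $N$ and $\tilde N$ equal $1$ at $Q=t=s=0$.

**Lemma 3.1** (cf. [I1, §5.8])**.** *We have $\tilde N\in1+\operatorname{Mat}(\mathcal A_-)$. Its $z^{-1}$-coefficient $\tilde\Phi$ satisfies $\partial_a\tilde\Phi=a\star$ for $a\in H(\tilde X)$.*

*Proof.* By (1) and Theorem 2.1(a), in the coordinates $\tilde\tau$ we have
$$z\partial_a\tilde N=\tilde N\,(a\star),\qquad z\delta_\omega\tilde N+\tilde\omega\tilde N=\tilde N\,(p^*\omega\,\star).$$
Here $\tilde\omega=(P^\circ)^{-1}\omega P^\circ$, with $\omega$ acting on each summand of $\mathbf H$ by cup product. Thus $\tilde\omega$ is nilpotent. Setting $Q=\tilde\tau=0$ shows that $\tilde\omega=(p^*\omega\,\star)^\circ$, so it is independent of $z$.

We show that the coefficient of $Q^A\tilde\tau^I$ in $\tilde N$ has only negative powers of $z$ when $(A,I)\ne(0,0)$. Induct on $\omega\cdot A+|I|$. If $I\ne0$, use the first equation. If $I=0$, use the second equation and the fact that
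$$\big(z(\omega\cdot A)+\operatorname{ad}\tilde\omega\big)^{-1}$$
is a polynomial in $z^{-1}$ without constant term. Finally, the $z^0$-coefficient of the first equation gives $\partial_a\tilde\Phi=a\star$. ∎

Thus the derivatives of $\tilde\Phi$ are the generating functions (4) of $\tilde X$. Put $T=\tilde\Phi\mathbf 1$. Then
$$\partial_aT=La\qquad(a\in H(\tilde X)).\tag{5}$$

Write $s_j=\sigma_j+s_j'$, where $\sigma_j$ is the $H^2(Z)$-component. Consider tuples $d=(d_j)$ in which each $d_j\in H_2(Z;\mathbb R)$ is a sum of classes of holomorphic spheres, possibly zero. Put
$$y_j^{d_j}=w^{\rho\cdot d_j}e^{\sigma_j\cdot d_j},\qquad y^d=\prod_jy_j^{d_j},\qquad |d|=\sum_j\omega\cdot i_*d_j .$$
Let $\mathcal R\subset\mathcal A$ consist of all series
$$\sum_{A,I}\ \sum_{|d|\le\omega\cdot A}Q^A\,(t,s')^I\,y^d\,c_{A,I,d},\qquad c_{A,I,d}\in\mathbb C[\sigma,z^{\pm1}][[w]].\tag{6}$$
The inner sum is finite by Gromov compactness. The set $\mathcal R$ is a subring. It is stable under $[\,\cdot\,]_-$ and under the partial derivatives in $t$ and $s$.

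**Lemma 3.2.** *The expression (6) is unique. Hence $\mathcal R$ is $w$-adically complete, and $w\mathcal R$ consists of the series in which every $c_{A,I,d}$ is divisible by $w$.*

*Proof.* Suppose (6) is zero. Fix $A$, $I$, and a monomial in $w,z$. Its coefficient is a finite sum of terms $e^{\sum_j\sigma_j\cdot d_j}$ times polynomials in $\sigma$. Distinct exponentials are linearly independent over the polynomial ring, so all these polynomials vanish. ∎

An element $y^d$ may contain a negative power of $w$. Lemma 3.2 allows us to set $w=0$ while keeping the $y^d$ as independent symbols.

**Proposition 3.3.** *The matrices $N^{\pm1}$ have entries in $\mathcal R$. Put $G=N^{-1}P^\circ N$. Then $\tilde N=NU$, where*
$$U=\sum_{m\ge0}U^{(m)},\qquad U^{(0)}=1,\qquad U^{(m+1)}=-\big[(G-1)U^{(m)}\big]_- .\tag{7}$$
*In particular, $\tilde N$ has entries in $\mathcal R$, and $\tilde N\equiv N\pmod{w\mathcal R}$.*

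*Proof.* Since $\tau^\circ=h+O(w)$, the matrix $N_X$ has entries in $\mathcal R$, and
$$N_X\equiv M_X(t;Qe^h)\pmod{w\mathcal R}.\tag{8}$$
Let $\varsigma_j^+$ be the $O(w)$ part of $\varsigma_j^\circ$, and let $M_{Z,d}$ be the coefficient of $Q_Z^d$ in $M_Z$. By (3),
$$N_j=e^{(\sigma_j-\varsigma_j^+)/z}\sum_dQ^{i_*d}\,e^{h_j\cdot d}\,y_j^d\,M_{Z,d}(\varsigma_j^++s_j').\tag{9}$$
This has entries in $\mathcal R$, because cup product with $\sigma_j$ is nilpotent.

At $Q=t=s'=0$ we have $N=1\oplus\bigoplus_j e^{\sigma_j/z}$, which is invertible over $\mathcal R$. A geometric series in $(Q,t,s')$ then shows that $N$ is invertible over $\mathcal R$.

It follows that $G\in1+w\operatorname{Mat}(\mathcal R)$. So (7) converges in $\mathcal R$ to a matrix $U\equiv1\pmod{w\mathcal R}$ satisfying $U=1-[(G-1)U]_-$. Thus $U\in1+\operatorname{Mat}(\mathcal A_-)$ and $GU\in\operatorname{Mat}(\mathcal A_+)$.

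Put $U'=N^{-1}\tilde N$. By Lemma 3.1, $U'$ and its inverse lie in $1+\operatorname{Mat}(\mathcal A_-)$. Also $GU'=P$, which is invertible over $\mathcal A_+$. Hence
$$(U')^{-1}U=P^{-1}GU$$
lies in both $1+\operatorname{Mat}(\mathcal A_-)$ and $\operatorname{Mat}(\mathcal A_+)$. It therefore equals $1$. ∎

## 4. Proof of Theorem A

Assume first that all $\beta_i$ are even. In this section, congruences are modulo $w\mathcal R$.

By Proposition 3.3 and (2), $T$ has entries in $\mathcal R$ and $T\equiv(t;s)$. So its Jacobian with respect to $(t,s)$ is congruent to $1$, and is invertible over $\mathcal R$.

Let $V_l=\partial_{p^*\alpha_l}$ be the constant vector field in the coordinates $\tilde\tau$. By (5), $V_lT=(\alpha_l;i^*\alpha_l,\dots,i^*\alpha_l)$. By the chain rule, the coefficients of $V_l$ in the coordinates $(t,s)$ lie in $\mathcal R$, and $V_lt\equiv\alpha_l$. Thus $V_l$ preserves $\mathcal R$ and $w\mathcal R$. Proposition 3.3 and (8) now give
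$$\big(V_1\cdots V_k\tilde\Phi\big)^{XX}\equiv\partial_{\alpha_1}\cdots\partial_{\alpha_k}\Phi_X(t;Qe^h).\tag{10}$$

Apply the right side to $\omega$ and pair with $\omega$. By (4) and the divisor axiom, the coefficient of $Q^A$ is
$$e^{h\cdot A}(\omega\cdot A)^2\sum_m\frac1{m!}\langle\alpha_1,\dots,\alpha_k,\underbrace{t,\dots,t}_m\rangle^X_A .$$
This series is nonzero by hypothesis. By (10) and Lemma 3.2, the coefficient of $Q^A$ in $V_1\cdots V_k\tilde\Phi$, in the coordinates $(t,s)$, is nonzero.

Suppose the conclusion of the theorem fails. Let $\mathfrak a\subset\mathcal A$ be the ideal of series involving only monomials $Q^{A'}$ with $\omega\cdot A'>\omega\cdot A$. This ideal is the same in both coordinate systems, because the change of variables fixes $Q$. By (4) for $\tilde X$, the matrix $V_1\cdots V_k\tilde\Phi$ agrees modulo $\mathfrak a$ with a matrix independent of $Q$ and $\tilde\tau$. Since $A\ne0$, its $Q^A$-coefficient in the coordinates $(t,s)$ vanishes. This is a contradiction.

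Now allow odd insertions. We may take the $\beta_i$ homogeneous. The number of odd ones is even, say $2g$. Let $\mathbb T$ be the standard symplectic torus of dimension $2g$. Holomorphic spheres in $\mathbb T$ are constant. So, for any $Y$, the invariants of $Y\times\mathbb T$ vanish outside $H_2(Y)$, and the product formula gives
$$\langle\gamma_1\times\eta_1,\dots,\gamma_m\times\eta_m\rangle^{Y\times\mathbb T}_A=\pm\langle\gamma_1,\dots,\gamma_m\rangle^Y_A\int_{\mathbb T}\eta_1\cdots\eta_m .\tag{11}$$

Multiply the odd $\beta_i$ by the distinct members of a basis of $H^1(\mathbb T)$, and all other insertions by $1$. This gives a nonzero invariant of $X\times\mathbb T$ with even insertions. The blow-up of $X\times\mathbb T$ along $Z\times\mathbb T$ is $\tilde X\times\mathbb T$. Apply the even case to the classes $\alpha_l\times1$, and then apply (11) with $Y=\tilde X$. This proves the theorem in general.

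The last assertion of the theorem follows from $p^*\mathrm{pt}=\mathrm{pt}$. ∎

## 5. Proof of Theorem C

### 5.1. The first correction to $P^\circ$

Write $P^\circ=1+wR(z)+O(w^2)$, where $R(z)$ is polynomial in $z$.

**Lemma 5.1.** *We have $R^{XX}=0$ and $R^{Xj}=0$. Moreover*
$$R^{jX}(z)=R^{jX}(0)-z\,\zeta_j^{-1}i^*,\qquad R^{jX}(0)\,\mathrm{pt}=0 .$$

*Proof.* The equality $R^{Xj}=0$ is part of Theorem 2.1(b). By homogeneity, $R^{jX}(0)$ raises cohomological degree by two, so it kills $\mathrm{pt}$.

Let $\theta=q\partial_q=-\frac1{r-1}w\partial_w$. Compatibility of $\Psi$ with the connection in this direction gives
$$z\theta\Psi^\circ+\Lambda\Psi^\circ=\Psi^\circ\,\Xi,\tag{12}$$
where
$$\Xi=-(E\star)^\circ,\qquad \Lambda=\theta\tau^\circ\oplus\bigoplus_j\Big(\theta\varsigma_j^\circ-\frac{\rho}{r-1}\Big).$$
Both $\Xi$ and $\Lambda$ are independent of $z$. By (b), $\Lambda^{XX}=O(w)$ and $\Lambda^{jj}=-\zeta_j/w+O(1)$.

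The matrix $\Gamma=(\theta L)L^{-1}$ is constant, and its $X$-row is zero. Since $L(e_{r-2}(\gamma))=(0;q\gamma,\dots,q\gamma)$, we have
$$L^{-1}(\alpha;0)=p^*\alpha-q^{-1}e_{r-2}(i^*\alpha).$$
Applying $\theta L$ gives $\Gamma^{jX}=-i^*$.

Put $\Delta'=(\theta\Delta)\Delta^{-1}$. This is a constant block scalar matrix with zero $X$-block. Substituting $\Psi^\circ=\Delta P^\circ L$ in (12) gives
$$z(P^\circ)^{-1}\Delta'P^\circ+z(P^\circ)^{-1}\theta P^\circ+z\Gamma+(P^\circ)^{-1}\Lambda P^\circ=L\Xi L^{-1}.$$
Hence the left side is independent of $z$.

The $w^0$-coefficient of its $jX$-block is $-zi^*-\zeta_jR^{jX}(z)$. This gives the formula for $R^{jX}$.

The $Xj$-blocks of $(P^\circ)^{-1}$ are $O(w^2)$, and the $jX$-blocks of $P^\circ$ are $O(w)$. So the $XX$-block of the left side is
$$\Lambda^{XX}-\frac{zw}{r-1}R^{XX}(z)+O(w^2).$$
Thus $zR^{XX}(z)$ is independent of $z$, which forces $R^{XX}=0$. ∎

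### 5.2. Rescaling the point coordinate

Assume the hypotheses of Theorem C. Taking $\gamma=\mathrm{pt}_Z$ in hypothesis 2 shows that $X$ is not 2-RC.

Write $t=t'+x\cdot\mathrm{pt}$, where $t'$ has no component of top degree. Let $C$ be quantum multiplication by $\mathrm{pt}$ on $H(X)$, at the parameter $\tau^\circ+t$. All invariants of $X$ with two point insertions vanish, so
$$\partial_xC=0,\qquad C\,\mathrm{pt}=0,\qquad C^2=0 .$$
The last equality uses associativity. By (1),
$$N_X=N_X^0\,(1+xC/z),\qquad N_X^{-1}=(1-xC/z)(N_X^0)^{-1},\qquad N_X^0:=N_X|_{x=0}.\tag{13}$$

Let $\mathcal R'\subset\mathcal R$ be the subring of elements independent of $x$. Put
$$u=wx,\qquad \mathcal S=\mathcal R'[[u]]\subset\mathcal R .$$
The ring $\mathcal S$ is $(w,u)$-adically complete. It is stable under $[\,\cdot\,]_-$ and under the partial derivatives in $u,t',s$. **For the rest of this section, congruences are modulo $w\mathcal S$.** Note that $u\notin w\mathcal S$.

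By Lemma 5.1, the $X$-row of $P^\circ-1$ is $O(w^2)$, and the other rows are $O(w)$. Inserting (13) into $G=N^{-1}P^\circ N$ shows that $G-1$ has entries in $(w,u)\mathcal S$. It also shows that $G\equiv1+W$, where the only possibly nonzero blocks of $W$ are
$$W^{XX}=u^2\,CDC,\qquad W^{jX}=u\,z^{-1}N_j^{-1}R^{jX}(z)N_X^0\,C ,$$
for some matrix $D$ over $\mathcal R'$.

Every block of $W$ ends in $C$, and the $X$-row of $[W]_-$ begins with $C$. Since $C^2=0$, we get $W[W]_-=0$. Therefore (7) converges in $\mathcal S$, and
$$U\equiv1-[W]_- .\tag{14}$$

Let $\Phi^0$, $\Phi_j$ and $U_1$ be the $z^{-1}$-coefficients of $N_X^0$, $N_j$ and $U$. Since $\tilde N=NU$, equations (2) and (14) give
$$T=(t;s)+U_1\mathbf 1,\qquad \tilde\Phi^{jj}=\Phi_j+U_1^{jj}\equiv\Phi_j .\tag{15}$$

Define $\nu=i^*\Phi^0\,\mathrm{pt}$. We have $C1=\mathrm{pt}$ and $i^*\mathrm{pt}=0$. So Lemma 5.1 shows that the $z^{-1}$-coefficient of $W^{jX}1$ is
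$$u\Big(R^{jX}(0)-\zeta_j^{-1}\big(i^*\Phi^0-\Phi_j\,i^*\big)\Big)\mathrm{pt}=-u\,\zeta_j^{-1}\nu .$$
Consequently
$$T_X-t\equiv Cb,\qquad T_j\equiv s_j+u\,\zeta_j^{-1}\nu ,\tag{16}$$
for some vector $b\in u^2H(X)\otimes\mathcal S$.

By (8), for $\gamma\in H(Z)$,
$$(\nu,\gamma)_Z\equiv\sum_{A\ne0,\ m}\frac{Q^Ae^{h\cdot A}}{m!}\langle\mathrm{pt},i_*\gamma,\underbrace{t',\dots,t'}_m\rangle^X_A .$$
Hypothesis 2 therefore gives
$$\nu\equiv\varphi\cdot\mathrm{pt}_Z,\qquad\varphi\in\mathbb C[[Q,t']].\tag{17}$$
Hypothesis 1 gives $\varphi\ne0$. Omitting the variable $x$ loses nothing here, because $X$ is not 2-RC.

### 5.3. Differentiating in the point direction of $\tilde X$

Let $V=w^{-1}\partial_{\mathrm{pt}}$, where the derivative is taken in the coordinates $\tilde\tau$. Write $T_X=T'+T^{\rm top}\,\mathrm{pt}$, where $T'$ has no component of top degree. By (5),
$$V(wT^{\rm top})=1,\qquad VT'=0,\qquad VT_j=0 .\tag{18}$$

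The functions $wT^{\rm top},T',T_j$ have entries in $\mathcal S$, and $wT^{\rm top}\equiv u$. By (16), their Jacobian with respect to $(u,t',s)$ is triangular modulo $(w,u)$, with ones on the diagonal. Hence it is invertible over $\mathcal S$. It follows from (18) that $V$ has coefficients in $\mathcal S$ in the coordinates $(u,t',s)$. So $V$ preserves $\mathcal S$ and $w\mathcal S$, and $Vu\equiv1$.

**Claim.** $V\nu\equiv0$.

Put $v=Vt'$. For a vector $a$ with coefficients in $\mathcal S$, write $\partial_aC=\sum_la^l\,\partial C/\partial t^l$. Symmetry of Gromov–Witten invariants gives $(\partial_vC)b=(\partial_bC)v$. Differentiating $C^2=0$ gives $C(\partial_bC)=-(\partial_bC)C$.

By (16) and $VT'=0$, the vector
$$v+(\partial_vC)b+C\,Vb$$
is congruent to a multiple of $\mathrm{pt}$. Applying $C$ gives
$$0\equiv Cv+C(\partial_bC)v=(1-\partial_bC)\,Cv .$$
Since $b$ is divisible by $u^2$, the matrix $1-\partial_bC$ is invertible over $\mathcal S$. So $Cv\equiv0$. Hence $V\nu=i^*(v\star\mathrm{pt})=i^*Cv\equiv0$, which proves the claim.

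By the claim and (16)–(18),
$$V\varphi\equiv0,\qquad Vs_j\equiv-\zeta_j^{-1}\varphi\cdot\mathrm{pt}_Z .$$
Among the variables $u,t',s$, the matrix $\Phi_j$ depends only on $s_j$. So (15) gives, by induction on $k$,
$$V^k\tilde\Phi^{jj}\equiv\big(-\zeta_j^{-1}\varphi\big)^k\,\partial_{\mathrm{pt}_Z}^k\Phi_j .\tag{19}$$

Suppose $Z$ is $k$-RC, with a nonzero $k$-point invariant in the class $d\ne0$. The groups $H_2(X;\mathbb Z)$ and $H_2(Z;\mathbb Z)$ are torsion-free, because the integral $H^3$ vanishes.

By (9) and (4), the coefficient of $y_j^d$ in $\partial^k_{\mathrm{pt}_Z}\Phi_j$, modulo $w$, is $Q^{i_*d}e^{h_j\cdot d}$ times the generating series in $s_j'$ of the $k$-point invariants of class $d$ with two further free insertions. This series is nonzero by the divisor axiom. The series $\varphi^k$ is nonzero and involves only $Q$ and $t'$. By Lemma 3.2, the right side of (19) is therefore not congruent to zero.

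Thus $\partial_{\mathrm{pt}}^k\tilde\Phi\ne0$. For $k\ge2$, the class zero does not contribute to (4). Hence $\tilde X$ is $k$-RC. ∎

## 6. Proof of Theorem B

Let $B$ be the Barlow surface [Ba]. It is a simply connected smooth projective surface of general type with $p_g=0$ and $K_B^2=1$. Let $S$ be $\mathbb P^2$ blown up at eight points. This pair was used by Ruan [R] to distinguish symplectic structures on diffeomorphic manifolds. Blow-ups of products along graphs appear in McDuff [Mc].

The intersection forms of $B$ and $S$ are both $\langle1\rangle\oplus8\langle-1\rangle$. By the Whitehead–Milnor theorem [Mi], there is an orientation-preserving homotopy equivalence $f:S\to B$. We take $f$ smooth, and use only that it has degree one.

For $n\ge4$, fix $o\in\mathbb P^{n-4}$ and put
$$F=S\times\mathbb P^{n-4},\qquad X=B\times F,\qquad Z=\{(f(a),a,o):a\in S\}.$$
Give $X$ a product Kähler form $\varepsilon\omega_B+\omega_S+\omega_{FS}$. Its restriction to $Z\cong S$ is $\omega_S+\varepsilon f^*\omega_B$. For small $\varepsilon>0$, this form is symplectic and deformation equivalent to $\omega_S$. The real codimension of $Z$ is $2r$, where $r=n-2=\dim_{\mathbb C}F\ge2$. Neither $X$ nor $Z$ has odd integral cohomology.

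**The centre is $k$-RC for every $k$.** Let $\ell\in H_2(S)$ be the class of a general line. The invariant of $S$ in the class $d\ell$ with $3d-1$ point insertions is the number of rational plane curves of degree $d$ through $3d-1$ general points [GP]. This number is positive for every $d\ge1$.

**Point invariants of $X$.** A very general point of $B$ lies on no rational curve, because $B$ is of general type. So an invariant of $X$ with a point insertion vanishes unless its class $A$ lies in $H_2(F)$. For such a class, the product formula gives
$$\langle\mathrm{pt},\beta_1,\dots,\beta_m\rangle^X_A=\langle\mathrm{pt},\beta_1|_F,\dots,\beta_m|_F\rangle^F_A .\tag{20}$$

**Hypothesis 2.** If $\gamma\in H^{>0}(Z)$, then $i_*\gamma$ has degree greater than $2r=\dim_{\mathbb R}F$. So it restricts to zero on $F$, and (20) gives the required vanishing.

**Hypothesis 1.** The intersection number of $Z$ with a fibre $F$ is $\deg f=1$, so $(i_*1)|_F=\mathrm{pt}_F$. By (20), it suffices to show that $F$ is 2-RC. For $n=4$, we have $\langle\mathrm{pt},\mathrm{pt}\rangle^S_\ell=1$. For $n>4$, let $\ell'$ be the line class of $\mathbb P^{n-4}$, and let $H,H'$ be the hyperplane classes coming from $\mathbb P^2$ and $\mathbb P^{n-4}$. The product formula for three-point invariants gives
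$$\langle\mathrm{pt},\mathrm{pt},H\times H'\rangle^F_{(\ell,\ell')}=\langle\mathrm{pt},\mathrm{pt},H\rangle^S_\ell\,\langle\mathrm{pt},\mathrm{pt},H'\rangle^{\mathbb P^{n-4}}_{\ell'}=1 .$$

Theorem C now shows that $X$ is not 2-RC, and that its blow-up along $Z$ is $k$-RC for all $k$. ∎

## Appendix. The initial conditions for the examples

In Section 6, $H(X)$ is generated by $H^2(X)$ and $i^*$ is surjective. The next proposition therefore shows that Theorem B needs only part (a) of Theorem 2.1.

**Proposition.** *Suppose that $H(X)$ is generated by $H^2(X)$ and that $i^*:H(X)\to H(Z)$ is surjective. Then any $\tau,\varsigma_j,\Psi$ satisfying Theorem 2.1(a) also satisfy (b), after renumbering the $j$.*

*Proof.* **Step 1: homogeneity and linearity.** Give the variables their usual degrees: $\deg Q^A=2c_1(X)\cdot A$, and the coordinate dual to a class $a$ has degree $2-\deg a$. Let $\mathfrak g$ be the derivation in $Q,q,\tilde\tau$ that multiplies a monomial by half its degree.

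For $\tilde X$ we have $\nabla_{z\partial_z}+\nabla_{\mathfrak g}=z\partial_z+\mathfrak g+\mu$. On the target, the same operator has an additional term in $z^{-1}$, which vanishes exactly when $\tau$ and the $\varsigma_j$ are homogeneous of degree two. It must vanish, because $\Psi^{\pm1}$ have no pole in $z$. So $\Psi$ intertwines the operators $z\partial_z+\mathfrak g+\mu$. This says that $\Psi_X$ has degree $0$ and each $\Psi_j$ has degree $-r$.

Compatibility with $\nabla_{\delta_\eta}$ at $Q=\tilde\tau=0$, together with the divisor axiom, shows that $\Psi^\circ$ commutes with cup product by every $\eta\in H^2(X)$. Hence $\Psi^\circ$ is $H(X)$-linear. So is $L$.

**Step 2: the operator $\Xi$.** Every nonconstant stable map contributing at $Q=0$ lies in a fibre of $\pi$, where it has some degree $m\ge1$. With two marked points, the complex virtual dimension is $n-1+(r-1)m$, where $n=\dim_{\mathbb C}X$. Evaluation factors through $E\times_ZE$, which has complex dimension $n+r-2$. So only $m=1$ contributes.

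Lines in the fibres are regular, and one line joins any two distinct points of a fibre. Their two-point invariant is therefore $\int_Z\pi_*(a|_E)\,\pi_*(b|_E)$. It follows that
$$\Xi\,p^*\alpha=-e_0(i^*\alpha),\qquad \Xi\,e_l(\gamma)=e_{l+1}(\gamma)\quad(l<r-2),$$
$$\Xi\,e_{r-2}(\gamma)=\iota_*(\xi^{r-1}\pi^*\gamma)-q\,e_0(\gamma).$$
Evaluating on $p^*\alpha$ and $w^{l+1}e_l(\gamma)$ gives
$$K:=L\Xi L^{-1}=w^{-1}K_{-1}+K_0+O(w),\qquad K_{-1}=\operatorname{diag}(0,-\zeta_0,\dots,-\zeta_{r-2}),$$
and shows that the $X$-row of $K$ is $O(w)$. By homogeneity, $K_0$ raises cohomological degree by two.

**Step 3: the initial parameters.** Equation (12) uses only (a). At $z=0$ it shows that $\Lambda$ and $K$ are conjugate. By Step 1, $w\Lambda$ is regular at $w=0$, and its value there is scalar on each of the $r$ blocks. These scalars must be the $r$ distinct numbers $0,-\zeta_0,\dots,-\zeta_{r-2}$, in some order.

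By $H(X)$-linearity, the nonzero vector $\Psi^\circ(\mathrm{pt})|_{z=0}$ lies in the $X$-block. It is killed by $\Lambda$, because $\Xi\,\mathrm{pt}=0$. So the $X$-block has scalar $0$. After renumbering, homogeneity gives the stated forms of $\tau^\circ$ and $\varsigma_j^\circ$. Thus $\Lambda=w^{-1}K_{-1}+\Lambda_0+O(w)$, where $\Lambda_0$ is block diagonal and nilpotent.

**Step 4: the matrix $\Psi^\circ$.** Put $\Omega=\Psi^\circ L^{-1}$. Equation (12) becomes
$$z\theta\Omega+\Lambda\Omega=\Omega(K-z\Gamma).\tag{21}$$
Here $\Gamma^{XX}=0$. Inverting the Vandermonde matrix in $L$ shows that $\Gamma^{jj}$ is the average of the numbers $(l+1)/(r-1)$ for $0\le l\le r-2$. So $\Gamma^{jj}=r/(2(r-1))$.

Write the block row $a$ of $\Omega$ as $w^m(g+wg'+\cdots)$, with $g\ne0$ and $m\in\frac12\mathbb Z$. The coefficient of $w^{m-1}$ in (21) shows that $g$ is supported in the diagonal block. The coefficient of $w^m$ in that block gives
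$$z\Big(\Gamma^{aa}-\frac m{r-1}\Big)g=gK_0^{aa}-\Lambda_0^{aa}g .$$
The right side is a nilpotent linear operator applied to $g$. Hence $m=(r-1)\Gamma^{aa}$. That is, $m=0$ for the $X$-row and $m=r/2$ for the other rows.

By Step 1, $g$ is then homogeneous of degree zero, polynomial in $z$, and $H(X)$-linear. So $g(1)$ is a constant multiple of $1$. Each block is generated by $1$ as an $H(X)$-module, so $g$ is a nonzero scalar. This gives $\Psi^\circ=\Delta P^\circ L$, with $P^\circ=1+O(w)$ homogeneous of degree zero.

Finally, the $X$-rows of $K_0$ and $\Gamma$ vanish. So the $w^0$-coefficient of the $Xj$-block of (21) reads $0=-\zeta_j(g')^{Xj}$. Hence $(P^\circ)^{Xj}=O(w^2)$. ∎
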